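\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\IQ}{\mathbf Q}
\newcommand{\IR}{\mathbf R}
\newcommand{\IC}{\mathbf C}
\newcommand{\IP}{\mathbf P}
\newcommand{\IH}{\mathbf H}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\spc}[1]{\langle #1\rangle}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Weakly Bounded Height on Asymmetric Varieties]{Weakly Bounded Height and Unlikely Intersections on Asymmetric Subvarieties of $Y(1)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

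The Bounded Height Theorem controls the intersections of a subvariety of an algebraic torus with the algebraic subgroups of complementary dimension. In the second appendix to its effective version \cite{effBHC}, Habegger explains that the statement fails in a product of modular curves. There the height should instead grow like the logarithm of the complexity of the special subvariety.

We prove such a bound, and deduce cases of the Zilber--Pink Conjecture, for subvarieties of $Y(1)^n$ of every dimension and codimension. The hypothesis of the main theorem is purely numerical: the multidegrees of the variety must be far enough apart.

\section{A Brief Historical Overview in the Modular Setting}

We identify $Y(1)$ with the affine line by the $j$-invariant. We write $\Phi_N$ for the $N$th modular polynomial and $h$ for the absolute logarithmic Weil height.

\begin{theorem}[Habegger \cite{wbhc}]\label{thm:hab}
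Let $C\subset Y(1)^2$ be an irreducible curve over $\Qbar$ on which the two coordinates have different degrees. There is $c>0$ such that $h(p)\le c(1+\log N)$ whenever $p\in C(\Qbar)$ and $\Phi_N(p)=0$.
\end{theorem}

Habegger conjectured the same bound for all non-special curves. Combining Theorem \ref{thm:hab} with isogeny estimates and o-minimal point counting, he and Pila obtained a finiteness result beyond the Andr\'e--Oort Conjecture.

\begin{theorem}[Habegger and Pila \cite{HP12}]\label{thm:HP}
Let $C\subset Y(1)^n$ be an irreducible curve over $\Qbar$ that lies in no proper special subvariety. Suppose that the non-zero degrees of the coordinates on $C$ are distinct, with at most one repetition. Then only finitely many points of $C$ lie in a special subvariety of codimension at least $2$.
\end{theorem}

They called such curves asymmetric. Later work used $G$-functions to replace asymmetry by conditions at the boundary, see Daw and Orr \cite{DO} and Daw, Orr, and Papas \cite{DOP}. Building on the method for curves in $\mathcal A_2$ in \cite{OAI} and its companion papers, Papas recently removed all conditions in dimension three.

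\begin{theorem}[Papas \cite{Papas}]
An irreducible curve in $Y(1)^3$ that lies in no proper special subvariety has only finitely many points in special subvarieties of codimension at least $2$.
\end{theorem}

Less is known in higher dimension. For hypersurfaces the Zilber--Pink Conjecture follows from the Andr\'e--Oort Conjecture, proved for $Y(1)^n$ by Pila \cite{Pila}. There are results for varieties with sufficiently transcendental coefficients \cite{AEF,BD}, and the conjecture reduces to varieties over $\Qbar$ \cite{BD,generic}. Habegger and Pila \cite{HP16} reduced the case of $\Qbar$ to two statements. The first is a modular Ax--Schanuel Theorem, since proved by Pila and Tsimerman \cite{PT}. The second is a lower bound for Galois orbits, and this would follow from a suitable height upper bound.

\begin{question}
Do Theorems \ref{thm:hab} and \ref{thm:HP} extend to varieties of arbitrary dimension?
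\end{question}

This article gives a positive answer.

\section{A Weak Height Bound in Arbitrary Dimension}\label{sec:main}

Subvarieties are closed and, unless stated otherwise, defined over $\Qbar\subset\IC$.

Consider a partition $\{1,\dots,n\}=R_0\cup R_1\cup\dots\cup R_s$ in which only $R_0$ may be empty. We call $R_1,\dots,R_s$ the \emph{classes} and put $b_k=\min R_k$ for $k\ge1$. A \emph{weakly special} subvariety $S\subset Y(1)^n$ is an irreducible component of a set given by equations
\[
x_i=a_i\quad(i\in R_0),\qquad \Phi_{N_i}(x_{b_k},x_i)=0\quad(1\le k\le s,\ i\in R_k\smallsetminus\{b_k\})
\]
with $a_i\in\Qbar$. It is \emph{special} if all $a_i$ are singular moduli. It is the product of a point and of $s$ curves $S_k\subset Y(1)^{R_k}$, and every coordinate is a finite map on $S_k$. We put
\[
N(S)=\max_i N_i\quad\text{and}\quad \ell(S)=1+\log N(S)+\max_{i\in R_0}h(a_i),
\]
where empty maxima are $1$ and $0$, respectively.

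An irreducible subvariety $A\subset Y(1)^n$, possibly defined over $\IC$, lies in a smallest special subvariety $\spc A$. Its \emph{defect} is $\delta(A)=\dim\spc A-\dim A$. An irreducible $A\subset X$ is \emph{optimal} for $X$ if $\delta(A')>\delta(A)$ for all irreducible $A'$ with $A\subsetneq A'\subset X$. An optimal $A$ is a component of $X\cap\spc A$ and so is defined over $\Qbar$. In the formulation of \cite{HP16}, the Zilber--Pink Conjecture for $X$ says that $X$ has only finitely many optimal subvarieties.

Let $X\subset Y(1)^n$ be irreducible of dimension $r\ge1$. For a set $I$ of $r$ indices, the \emph{multidegree} $d_I(X)$ is the degree of the projection $X\to Y(1)^I$. It is $0$ if the projection is not dominant. We call $X$ \emph{asymmetric} if
\begin{equation}\label{eq:asym}
\max\{d_I(X),d_{I'}(X)\}>r^{2r+2}\min\{d_I(X),d_{I'}(X)\}
\end{equation}
whenever $I\ne I'$ and both multidegrees are non-zero. For a curve this says that the non-zero degrees of the coordinates are distinct.

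\begin{theorem}\label{thm:main}
Let $X\subset Y(1)^n$ be an irreducible asymmetric subvariety. There are a Zariski open and dense $U\subset X$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $S$ is weakly special and $p\in U$ is an isolated point of $X\cap S$, then $h(p)\le c\,\ell(S)$.
\item[(ii)] Only finitely many optimal subvarieties of $X$ meet $U$.
\end{enumerate}
\end{theorem}

If $S$ has no constant coordinate, the bound in (i) is $c(1+\log N(S))$. A singular modulus of discriminant $D$ has height $O_\epsilon(|D|^\epsilon)$ by Lemma 4.3 \cite{HP12}. So for all special $S$ the bound has the shape predicted by the Super Weakly Bounded Height Conjecture \cite{effBHC}.

A component $A$ of $X\cap S$, with $S$ special, is \emph{atypical} if $\dim A>\dim X+\dim S-n$. We obtain Pink's Conjecture for asymmetric varieties in the following strong form.

\begin{corollary}\label{cor:pink}
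Let $X\subset Y(1)^n$ be irreducible, asymmetric, and in no proper special subvariety. The union of its atypical subvarieties is not Zariski dense in $X$. In particular, neither is the set of points of $X$ lying in a special subvariety of codimension greater than $\dim X$.
\end{corollary}

\begin{example*}
Let $X\subset Y(1)^4$ be the surface parametrized by
\[
(x,\ y,\ x^{a}+y^{b},\ x^{a'}+y^{b'})\quad\text{with}\quad (b,a,b',a')=(10^2,10^4,10^6,10^{10}).
\]
Its multidegrees are $1,b,a,b',a'$ and, by Bernstein's Theorem, $\max\{ab',a'b\}=10^{12}$. The factor in \eqref{eq:asym} is $64$, so $X$ is asymmetric. Any two coordinates are algebraically independent. Hence the pairs $(x,y)\in\IC^2$ for which the four numbers are $j$-invariants of isogenous elliptic curves lie on finitely many algebraic curves.
\end{example*}

In two situations we can take $U=X$, and then we get the whole Zilber--Pink Conjecture. The first concerns general complete intersections.

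\begin{theorem}\label{thm:ci}
Let $1\le r<n$. There is $C=C(n)$ such that the following holds for all positive integers $e_1,\dots,e_n$ with $e_{i+1}\ge Ce_i$. Consider the $(n-r)$-tuples of polynomials over $\Qbar$ that have degree at most $re_i$ in $x_i$ for all $i$. Every tuple in a non-empty Zariski open subset of this space defines an irreducible $X\subset Y(1)^n$ of dimension $r$ with these properties.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $h(p)\le c\,\ell(S)$ for all weakly special $S$ of codimension at least $r$ and all $p\in(X\cap S)(\Qbar)$.
\item[(ii)] There are only finitely many optimal subvarieties of $X$. Only finitely many points of $X$ lie in a special subvariety of codimension at least $r+1$.
\end{enumerate}
\end{theorem}

The open set contains a dense set of tuples with integer coefficients. The second situation starts from an arbitrary variety, however degenerate.

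\begin{theorem}\label{thm:twist}
Let $X_0\subset Y(1)^n$ be any irreducible subvariety. There is $C=C(X_0)$ with the following property. Let $f_1,\dots,f_n\in\Qbar[x]$ have degrees $e_1,\dots,e_n\ge1$ with $e_{i+1}\ge Ce_1\cdots e_i$, and let $X=(f_1\times\dots\times f_n)(X_0)$.
\begin{enumerate}
\item[(i)] There is $c>0$ such that $h(p)\le c\,\ell(S)$ for all weakly special $S$ and all isolated points $p$ of $X\cap S$.
\item[(ii)] There are only finitely many optimal subvarieties of $X$.
\end{enumerate}
\end{theorem}

We do not prove the Zilber--Pink Conjecture for all subvarieties of $Y(1)^n$. The method says nothing when the multidegrees are equal, as they are in the open cases of Habegger's conjecture for curves. Nor does Theorem \ref{thm:main} cover $X\smallsetminus U$, whose components need not be asymmetric.

Here is an outline of the proofs.

{\bf Step I:} Siu's criterion for bigness bounds the height of one coordinate in terms of $r$ others, with quotients of multidegrees as coefficients. This use of Siu's criterion is taken from Habegger's proof of the Bounded Height Theorem \cite{BHC}. The same divisors show that the square roots of the multidegrees behave like absolute values of Pl\"ucker coordinates. Both facts are proved in Section \ref{sec:ineq}.

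{\bf Step II:} On $S$, all coordinates in one class have nearly the same height. If $p$ is isolated in $X\cap S$, then Rado's Theorem gives $r$ algebraically independent coordinates that omit a member of each class. So Step I bounds the height of each class by a multiple of the height of some class, or by a multiple of $\ell(S)$.

{\bf Step III:} These bounds may run in a cycle. In Section \ref{sec:cycles} we show that asymmetry makes every cycle contracting if the $r$ coordinates are well chosen. This gives Theorem \ref{thm:main}(i) in Section \ref{sec:generic}. Section \ref{sec:everywhere} removes the open set for the varieties in Theorems \ref{thm:ci} and \ref{thm:twist}.

{\bf Step IV:} Section \ref{sec:optimal} passes from heights to finiteness. The argument is that of Habegger and Pila \cite{HP16}, following the strategy of Pila and Zannier. We give it in detail because our height bound is known only on one variety.

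\section{Notation}

\subsection{Generalities}
We write $[n]=\{1,\dots,n\}$. For $I\subset[n]$ we abbreviate $I\cup\{t\}$ by $I+t$ and $I\smallsetminus\{i\}$ by $I-i$. The projection to the coordinates in $I$ is $\pi_I$. On $(\IP^1)^n$ and its subvarieties, $H_i$ is the pull-back of the class of a point under the $i$th projection. The height of $p=(p_1,\dots,p_n)$ is $h(p)=\max_i h(p_i)$.

A \emph{weight system of rank $r\ge 1$} is a family $d=(d_I)$ of non-negative real numbers, not all zero, indexed by the subsets of $[n]$ with $r$ elements. We set $d_I=0$ if $|I|\neq r$, and we call $I$ a \emph{basis} if $d_I>0$. The system is \emph{triangular} if
\begin{equation}\label{eq:tri}
(d_{J-t}\,d_{K+t})^{1/2}\le\sum_{j\in J-t}(d_{J-j}\,d_{K+j})^{1/2}
\end{equation}
whenever $|J|=r+1$, $|K|=r-1$, and $t\in J$. For $\eta>1$ it is \emph{$\eta$-separated} if the weights of any two distinct bases differ by a factor greater than $(\eta r)^{2r+2}$. The multidegrees of an asymmetric variety are $\eta$-separated for some $\eta>1$.

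\subsection{Heights of Isogenous Curves}

\begin{lemma}\label{lem:isog}
For $\theta>1$ there is $c(\theta)$ with the following property. If $S$ is weakly special, $p\in S(\Qbar)$, and $i,i'$ lie in the same class, then
\[
h(p_i)\le\theta h(p_{i'})+c(\theta)(1+\log N(S)).
\]
\end{lemma}
\begin{proof}
The elliptic curves with $j$-invariants $p_i$ and $p_{i'}$ are linked by an isogeny of degree at most $N(S)^2$. Their stable Faltings heights $h_F$ therefore differ by at most $\log N(S)$, by Lemma 5 \cite{Faltings}. By Proposition 2.1 \cite{Silverman} we have
\[
-O(1)\le h(j(E))-12h_F(E)\le6\log(1+h(j(E)))+O(1)
\]
with absolute constants. Thus $h(p_i)-6\log(1+h(p_i))\le h(p_{i'})+12\log N(S)+O(1)$, and the lemma follows.
\end{proof}

\section{Multidegrees and Height Inequalities}\label{sec:ineq}

No asymmetry is needed in this section.

\begin{proposition}\label{prop:ineq}
Let $X\subset Y(1)^n$ be irreducible of dimension $r\ge1$ and put $d_I=d_I(X)$.
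\begin{enumerate}
\item[(i)] The weight system $d$ is triangular.
\item[(ii)] Let $\eta>1$. There are a Zariski open and dense $U\subset X$ and a constant $c_0$ such that
\begin{equation}\label{eq:ht}
h(p_t)\le\eta^{1/2}r^2\max_{i\in I}\Bigl\{\frac{d_{I-i+t}}{d_I}h(p_i)\Bigr\}+c_0
\end{equation}
for all $p\in U(\Qbar)$, all bases $I$, and all $t\notin I$.
\end{enumerate}
\end{proposition}

Relations of the type \eqref{eq:tri} are known from the theory of Lorentzian polynomials \cite{BH}, see the work of Baker, Huh, Kummer, and Lorscheid \cite{BHKL}. We derive the form we need directly.

\begin{proof}
Let $\overline X$ be the closure of $X$ in $(\IP^1)^n$. Then $d_I$ is the intersection number of the $H_i$, $i\in I$, on $\overline X$.

Fix a basis $I$ and $t\notin I$, and put $J=I+t$. The functions $x_j$, $j\in J$, satisfy an irreducible polynomial relation $F=0$ on $X$, unique up to a scalar. Let $\alpha_j$ be the degree of $F$ in $x_j$, so $\alpha_t\ge1$. Let $e$ be the degree of $\Qbar(X)$ over the subfield generated by these functions. Then
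\begin{equation}\label{eq:partial}
d_{J-j}=e\alpha_j\quad\text{for all } j\in J.
\end{equation}
Put $I'=\{j\in I:\alpha_j>0\}$ and $\rho=|I'|\le r$. If $\rho=0$, then $x_t$ is constant on $X$. In this case $d_{K+t}=0$ for all $K$ with $r-1$ elements, and both \eqref{eq:tri} and \eqref{eq:ht} are clear.

Suppose $\rho\ge1$. Let $Z\subset(\IP^1)^{I'+t}$ be the closure of the zero set of $F$. It is irreducible of dimension $\rho$, and $\overline X$ maps onto it. Choose rational $u_j>0$ with $\sum_{j\in I'}1/u_j<1$. Consider the nef classes
\[
L=\sum_{j\in I'}u_j\alpha_jH_j\quad\text{and}\quad L'=\alpha_tH_t
\]
on $Z$. We have $H_j^2=0$, and the product of all $H_i$ with $i\in (I'+t)-j$ has degree $\alpha_j$ on $Z$. With $P=\prod_{j\in I'}u_j\alpha_j$ this gives
\[
(L^\rho)=\rho!\,\alpha_tP\quad\text{and}\quad \rho\,(L^{\rho-1}L')=\rho!\,\alpha_tP\sum_{j\in I'}\frac1{u_j}.
\]
So $(L^\rho)>\rho(L^{\rho-1}L')$. By Siu's criterion, Theorem 2.2.15 \cite{Laz}, this inequality implies that $L-L'$ is big. A positive multiple of $L-L'$ therefore has a non-zero section on $Z$. It pulls back to a non-zero section $\sigma$ on $\overline X$.

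Let $|K|=r-1$. Intersecting the divisor of $\sigma$ with the nef classes $H_k$, $k\in K$, yields
\[
\alpha_td_{K+t}\le\sum_{j\in I'}u_j\alpha_jd_{K+j}.
\]
The infimum of the right-hand side over the admissible $u_j$ is $\bigl(\sum_j(\alpha_jd_{K+j})^{1/2}\bigr)^2$. In view of \eqref{eq:partial} this is \eqref{eq:tri} when $J-t$ is a basis. Otherwise \eqref{eq:tri} is trivial. This proves (i).

For (ii) take all $u_j$ equal to a rational $u$ with $r<u\le\eta^{1/2}r$. The height attached to a line bundle is bounded from below where a given section does not vanish. Hence
\[
\alpha_th(p_t)\le u\sum_{j\in I'}\alpha_jh(p_j)+O(1)
\]
off the zero set of $\sigma$. This implies \eqref{eq:ht}. We obtain $U$ by removing these zero sets for the finitely many pairs $(I,t)$.
\end{proof}

\section{Exchange Cycles}\label{sec:cycles}

Throughout this section $d$ is a triangular and $\eta$-separated weight system of rank $r$, and $[n]=R_0\cup\dots\cup R_s$ is a partition. The \emph{profile} of $I\subset[n]$ is the tuple $(|I\cap R_k|)_{0\le k\le s}$.

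We assume that some basis contains none of the classes $R_1,\dots,R_s$ entirely. This property depends only on the profile. Let $I$ have the largest weight among the bases with that profile, and fix $t_k\in R_k\smallsetminus I$ for $1\le k\le s$. For $T\subset[n]\smallsetminus I$ and $B\subset I$ of equal cardinality we put
\[
M(T,B)=\bigl(d_{(I\smallsetminus B)\cup T}/d_I\bigr)^{1/2}\quad\text{and}\quad m(t,i)=M(\{t\},\{i\}).
\]
An \emph{exchange cycle} of length $\nu\geq 1$ consists of distinct $k_1,\dots,k_\nu\in\{1,\dots,s\}$ and of elements $i_{k_a}\in I\cap R_{k_a}$. Thus $\nu\le r$. Its \emph{weight} is
\[
m(t_{k_1},i_{k_2})\,m(t_{k_2},i_{k_3})\cdots m(t_{k_\nu},i_{k_1}).
\]

\begin{proposition}\label{prop:cycle}
Every exchange cycle of length $\nu$ has weight less than $(\eta r)^{-\nu}$.
\end{proposition}

We think of $M(T,B)$ as the absolute value of a minor of a matrix whose entries have absolute values $m(t,i)$. The following lemma justifies this. For a bijection $\sigma:T\to B$ put $w(\sigma)=\prod_{t\in T}m(t,\sigma(t))$, and let $\per(T,B)$ be the sum of all $w(\sigma)$.

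\begin{lemma}\label{lem:per}
We have $M(T,B)\le\per(T,B)$. Moreover, $2w(\sigma)\le M(T,B)+\per(T,B)$ for every bijection $\sigma:T\to B$.
\end{lemma}
\begin{proof}
We use induction on $|T|$. If $T$ is empty, all three quantities equal $1$. Otherwise fix $t\in T$. Apply \eqref{eq:tri} to $J=I+t$ and $K=(I\smallsetminus B)\cup(T-t)$, distinguishing each element of $J$ in turn. Only the terms indexed by $J\smallsetminus K=B+t$ can be non-zero. After dividing by $d_I$ we find that each of the numbers
\[
M(T,B)\quad\text{and}\quad m(t,i)M(T-t,B-i)\quad(i\in B)
\]
is at most the sum of the others. The first claim follows by induction. For the second put $i=\sigma(t)$. Then
\begin{align*}
2w(\sigma)&\le m(t,i)M(T-t,B-i)+m(t,i)\per(T-t,B-i)\\
&\le M(T,B)+\sum_{i'\in B}m(t,i')\per(T-t,B-i')=M(T,B)+\per(T,B).\qedhere
\end{align*}
\end{proof}

The next argument is an archimedean counterpart of the no-shortcut arguments in valuated matroid intersection, cf. Murota \cite{Murota}.

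\begin{proof}[Proof of Proposition \ref{prop:cycle}]
Put $\gamma=(\eta r)^{-r-1}$. Given an exchange cycle, let $T=\{t_{k_1},\dots,t_{k_\nu}\}$ and $B=\{i_{k_1},\dots,i_{k_\nu}\}$. The set $(I\smallsetminus B)\cup T$ differs from $I$ and has the same profile. Maximality of $d_I$ and separation give
\begin{equation}\label{eq:small}
M(T,B)<\gamma.
\end{equation}
So cycles of length $1$ have weight less than $\gamma$. This settles the case $r=1$.

Let $r\ge2$ and $\beta=2\gamma$, so $\beta\le(\eta r)^{-r}<1$. It suffices to prove by induction on $\nu$ that all cycles have weight less than $\beta$. Let $\nu\ge2$, take a cycle of length $\nu$ of largest weight $w_0$, and suppose that $w_0\ge\beta$.

Consider the complete directed graph with loops on the vertices $k_1,\dots,k_\nu$, and give the edge $k\to l$ the weight $m(t_k,i_l)$. Its simple cycles are exchange cycles. Those of length less than $\nu$ have weight less than $\beta$, and the others have weight at most $w_0$. Bijections $T\to B$ correspond to permutations of the vertices, and our cycle corresponds to a cyclic permutation $\sigma_0$. We claim that
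\begin{equation}\label{eq:others}
w(\sigma)\le\beta^2\quad\text{for all }\sigma\ne\sigma_0.
\end{equation}

This is clear if $\sigma$ has at least two orbits. Suppose that $\sigma$ is cyclic and choose $k$ with $\sigma(k)\ne\sigma_0(k)$. The edge $k\to\sigma(k)$, followed by the path from $\sigma(k)$ to $k$ along $\sigma_0$, is a simple cycle of length less than $\nu$. Remove it from the multigraph formed by the $2\nu$ edges of $\sigma_0$ and $\sigma$. In the remaining multigraph each vertex has equal in-degree and out-degree, so it decomposes into simple cycles. It has more than $\nu$ and fewer than $2\nu$ edges. Hence there are at least two cycles in the decomposition, and at most one has length $\nu$. As $\beta\le\min\{1,w_0\}$, the product of their weights is at most $\beta w_0$. Therefore $w_0w(\sigma)\le\beta^2w_0$, which proves \eqref{eq:others}.

Lemma \ref{lem:per}, \eqref{eq:small}, and \eqref{eq:others} now give
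\[
w_0\le M(T,B)+\sum_{\sigma\ne\sigma_0}w(\sigma)<\gamma+4r!\gamma^2\le2\gamma,
\]
because $4r!\le r^{r+1}$ for $r\ge2$. This contradicts $w_0\ge\beta$.
\end{proof}

\section{Generically Weakly Bounded Height}\label{sec:generic}

We first check that an isolated intersection provides the basis needed in Section \ref{sec:cycles}.

\begin{lemma}\label{lem:rado}
Let $W\subset Y(1)^n$ be irreducible of dimension $r\ge1$ and let $S$ be weakly special. If $W\cap S$ has an isolated point, then there is $I$ with $d_I(W)>0$ that contains no class of $S$ entirely.
\end{lemma}
\begin{proof}
The sets $I$ with $d_I(W)>0$ are the bases of the algebraic matroid of the coordinate functions on $W$. Its rank function is $\rk(B)=\dim\overline{\pi_B(W)}$. A set is independent in the dual matroid precisely when it is disjoint from some basis. The dual rank function is $\rk^*(B)=|B|-r+\rk([n]\smallsetminus B)$. By Rado's Theorem, Theorem 11.2.2 \cite{Oxley}, the classes have a system of representatives that is independent in the dual matroid provided that $\rk^*(B)\ge\kappa$ for every union $B$ of $\kappa$ classes.

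Let $B$ be such a union and let $p$ be isolated in $W\cap S$. We work in the copy of $Y(1)^B$ through $p$. Its intersection with $W$ is a fiber of $\pi_{[n]\smallsetminus B}|_W$, so it has dimension at least $r-\rk([n]\smallsetminus B)$ at $p$. Its intersection with $S$ is a product of $\kappa$ curves. The dimension theorem for intersections in affine space gives
\[
0\ge r-\rk([n]\smallsetminus B)+\kappa-|B|=\kappa-\rk^*(B).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:generic}
Let $d$ be a triangular and $\eta$-separated weight system of rank $r$, and let $c_0\geq0$. There is $c=c(n,d,\eta,c_0)$ with the following property. Let $S$ be weakly special and suppose that some basis contains no class of $S$ entirely. If $p\in S(\Qbar)$ satisfies \eqref{eq:ht} for all bases $I$ and all $t\notin I$, then $h(p)\le c\,\ell(S)$.
\end{proposition}
\begin{proof}
Choose $I$ and $t_1,\dots,t_s$ as in Section \ref{sec:cycles} for the partition of $S$, and put $y_k=h(p_{t_k})$. The implied constants below depend only on $n,d,\eta,c_0$.

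By \eqref{eq:ht}, for each $k$ we can choose $i\in I$ with
\[
y_k\le\eta^{1/2}r^2m(t_k,i)^2h(p_i)+c_0.
\]
If $i\in R_0$, then $y_k=O(\ell(S))$. Otherwise $i\in R_l$ for some $l\ge1$, and we draw an arrow $k\to l$. Lemma \ref{lem:isog} with $\theta=\eta^{1/2}$ gives
\begin{equation}\label{eq:arrow}
y_k\le\eta r^2m(t_k,i)^2\,y_l+O(\ell(S)).
\end{equation}

A cycle of $\nu$ arrows, together with the chosen elements $i$, is an exchange cycle. Let $w$ be its weight. Composing \eqref{eq:arrow} around it and using Proposition \ref{prop:cycle}, we get
\[
y_k\le(\eta r^2)^\nu w^2y_k+O(\ell(S))\le\eta^{-\nu}y_k+O(\ell(S))
\]
for each $k$ on the cycle. As $\eta>1$ we conclude $y_k=O(\ell(S))$.

Starting from any $k$, after at most $n$ arrows we reach either a cycle or a vertex that no arrow leaves. So \eqref{eq:arrow} yields $y_k=O(\ell(S))$ for all $k$. Lemma \ref{lem:isog} bounds the other coordinates in each class. The coordinates in $R_0$ have height at most $\ell(S)$.
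\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Choose $\eta>1$ such that the multidegrees of $X$ are $\eta$-separated. Take $U$ and $c_0$ from Proposition \ref{prop:ineq}. If $p\in U$ is isolated in $X\cap S$, then Lemma \ref{lem:rado} shows that Proposition \ref{prop:generic} applies.
\end{proof}

\section{Weakly Bounded Height}\label{sec:everywhere}

In this section we prove the height bounds that have no exceptional set.

\begin{proof}[Proof of Theorem \ref{thm:twist}(i)]
Apply Proposition \ref{prop:ineq} with $\eta=2$ to $X_0$, then to the components of the complement of the resulting open set, and so on. This writes $X_0$ as the union of a finite set and finitely many sets $U_W$. Each $U_W$ is open and dense in an irreducible $W\subset X_0$ of positive dimension, and \eqref{eq:ht} holds on $U_W$ for the dimension and the multidegrees of $W$. These data do not depend on $f=f_1\times\dots\times f_n$.

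For each $W$ define a weight system by
\[
d_I=d_I(W)\,e_I\quad\text{where}\quad e_I=\prod_{i\in I}e_i.
\]
It is triangular, since every non-zero term in \eqref{eq:tri} gets multiplied by $(e_Je_K)^{1/2}$. Let $I\ne I'$ have the same cardinality, and suppose that the largest element $j$ of their symmetric difference lies in $I$. Then $j\ge2$ and $e_I/e_{I'}\ge e_j/(e_1\cdots e_{j-1})\ge C$. So all these systems are $2$-separated if $C$ is large in terms of $X_0$.

Let $p$ be isolated in $X\cap S$. Apart from finitely many exceptions we have $p=f(q)$ with $q\in U_W$ for some $W$. Since $h(p_i)=e_ih(q_i)+O(1)$, the point $p$ satisfies \eqref{eq:ht} for $d$, with a constant depending on $f$ and $W$. As $f$ is finite, $f(W)$ is an irreducible subvariety of $X$, and $p$ is isolated in $f(W)\cap S$. A set of coordinates is algebraically independent on $f(W)$ if and only if it is so on $W$. By Lemma \ref{lem:rado} some basis of $d$ contains no class of $S$ entirely. Proposition \ref{prop:generic} completes the proof.
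\end{proof}

For complete intersections we use the openness of ampleness.

\begin{lemma}\label{lem:ample}
Let $1\le r<n$. There is an integer $\lambda=\lambda(n,r)\geq 1$ with the following property. Let $e_1,\dots,e_n\ge1$, and let $\overline X\subset(\IP^1)^n$ be the zero scheme of a general $(n-r)$-tuple of sections of $\mathcal O(re_1,\dots,re_n)$. Then
\begin{equation}\label{eq:ample}
\lambda\sum_{i\in I}e_iH_i-e_tH_t
\end{equation}
is ample on $\overline X$ whenever $|I|=r$ and $t\notin I$.
\end{lemma}
\begin{proof}
Put $q=n-r$. An irreducible subvariety of $(\IP^1)^q$ of positive dimension contains $r+1$ points at which some coordinate takes distinct values. So vanishing on it imposes at least $r+1$ independent conditions on a section of $\mathcal O(r,\dots,r)$. If $q$ such sections have infinitely many common zeros, then one of them vanishes on a positive-dimensional component of the zero set of its predecessors. Hence these $q$-tuples form a set of codimension at least $r+1$.

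We apply this to the fibers of $\pi_I:(\IP^1)^n\to(\IP^1)^I$, where $|I|=r$. Restriction of sections to a fiber is surjective, and the fibers form a family of dimension $r$. So we may fix $q$ sections of $\mathcal O(r,\dots,r)$ on $(\IP^1)^n$ such that every $\pi_I$ is finite on their zero scheme $V$. Then $\sum_{i\in I}H_i$ is ample on $V$. Choose $\lambda$ such that all classes $\lambda\sum_{i\in I}H_i-H_t$ are ample on $V$.

Now pull back by the finite morphism $(x_i)\mapsto(x_i^{e_i})$. We obtain $q$ sections of $\mathcal O(re_1,\dots,re_n)$ on whose zero scheme the classes \eqref{eq:ample} are ample. Ampleness on the fibers of a proper morphism is an open condition on the base, by Theorem 1.2.17 \cite{Laz}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}(i)]
Choose $C\ge4r\lambda(n,r)$ for all $r<n$. Let $\overline X$ be as in Lemma \ref{lem:ample}. By Bertini's Theorem we may assume that it is irreducible of dimension $r$ and meets $Y(1)^n$. Put $X=\overline X\cap Y(1)^n$. Heights of ample classes are bounded from below, so
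\begin{equation}\label{eq:ci}
e_th(p_t)\le\lambda\sum_{i\in I}e_ih(p_i)+O(1)
\end{equation}
for all $p\in X(\Qbar)$, all $I$ with $|I|=r$, and all $t\notin I$.

Let $p\in X\cap S$ be algebraic, where $S$ has dimension $s\le n-r$. We may assume $s\ge1$. Put $t_k=\max R_k$ and $y=\max_{1\le k\le s}e_{t_k}h(p_{t_k})$. Choose $I$ disjoint from $\{t_1,\dots,t_s\}$. If $i\in I\cap R_k$ with $k\ge1$, then $e_i\le e_{t_k}/C$, and Lemma \ref{lem:isog} gives
\[
e_ih(p_i)\le 2y/C+O(\ell(S)).
\]
The same holds for $i\in R_0$. Now \eqref{eq:ci} yields $y\le y/2+O(\ell(S))$. So $y=O(\ell(S))$, and Lemma \ref{lem:isog} bounds $h(p)$.
\end{proof}

\section{Optimal Subvarieties}\label{sec:optimal}

The remaining statements will follow from the next proposition.

\begin{proposition}\label{prop:finite}
Let $X\subset Y(1)^n$ be irreducible, let $U\subset X$ be Zariski open, and let $c>0$. Suppose that $h(p)\le c\,\ell(S)$ whenever $S$ is weakly special and $p\in U$ is isolated in $X\cap S$. Then only finitely many optimal subvarieties of $X$ meet $U$.
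\end{proposition}

\subsection{Results from the Literature}
Let $\mathcal F$ be the standard fundamental domain in the upper half-plane $\IH$. Definable means definable in $\IR_{\rm an,exp}$. The restriction of $j$ to $\mathcal F$ is definable. We use four known results.

(A) \emph{Isogeny estimate} (Masser and W\"ustholz \cite{MW}, in the form of Th\'eor\`eme 1.4 \cite{GR}). Suppose that two elliptic curves over a number field of degree $D$ are isogenous over $\Qbar$, and that one has $j$-invariant $x$. Then there is an isogeny between them of degree $O(D^2(1+h(x)+\log D)^2)$.

(B) \emph{Counting} (Corollary 7.2 \cite{HP16}, a variant of the Pila--Wilkie Theorem). Let $\mathcal Z\subset\IR^{m}\times\IR^{m'}$ be definable and let $\epsilon>0$. There is $c$ with the following property. Let $T\geq 1$, and let $\Sigma\subset\mathcal Z$ consist of points $(y,z)$ such that the coordinates of $y$ have degree at most $2$ and multiplicative height at most $T$. Suppose that more than $cT^\epsilon$ values of $z$ occur in $\Sigma$. Then there is a continuous path $(y,z):[0,1]\to\mathcal Z$ such that $y$ is semi-algebraic, $z$ is not constant, and $z(0)$ occurs in $\Sigma$.

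(C) \emph{Ax--Schanuel} (Pila and Tsimerman \cite{PT}). Let $l\ge1$ and let $z_1,\dots,z_l$ be non-constant holomorphic maps from a disc to $\IH$. Suppose that no two of the $j(z_i)$ satisfy a modular equation identically. Then the $z_i$ and $j(z_i)$ generate a field of transcendence degree at least $l+1$ over $\IC$.

(D) \emph{Geometric finiteness} (Propositions 4.5 and 6.6 \cite{HP16}, unconditional by \cite{PT}). Let $A$ be optimal for $X$. Let $B$ be the set of coordinates that are constant on $A$, and let $a=\pi_B(A)$. Then $\spc A=\spc a\times T$, where $T\subset Y(1)^{[n]\smallsetminus B}$ is a special subvariety from a finite set depending only on $X$.

\subsection{Optimal Subvarieties of Small Height}

\begin{lemma}\label{lem:points}
Let $X\subset Y(1)^n$ be irreducible and let $c>0$. Only finitely many points $p$ are optimal for $X$ and satisfy $h(p)\le c\,\ell(\spc p)$.
\end{lemma}
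\begin{proof}
Let $X$ be defined over the number field $F$. Let $p$ be such a point and put $D=[F(p):F]$. In the partition of $\spc p$, the set $R_0$ indexes the coordinates that are singular moduli. The classes $R_1,\dots,R_s$ are the isogeny classes of the other coordinates, and the $N_i$ are minimal isogeny degrees. We have $\delta(p)=s$.

Let $\Delta$ be the maximum of $N=N(\spc p)$ and the absolute values of the discriminants of the $p_i$, $i\in R_0$. A bound for $\Delta$ leaves finitely many possibilities for $\spc p$, and $p$ is isolated in $X\cap\spc p$. So it suffices to bound $\Delta$.

By Siegel's lower bound for class numbers the discriminants are $O(D^3)$. A singular modulus of discriminant $D'$ has height $O(|D'|^{1/2})$. Hence $h(p)=O(D^{3/2}+\log N)$. Now (A) bounds $N$ by a fixed power of $2D$, and therefore
\begin{equation}\label{eq:lgo}
\Delta\le(2D)^\kappa
\end{equation}
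with $\kappa$ independent of $p$.

Fix the partition. Let $y$ consist of numbers $\tau_i\in\IC=\IR^2$ for $i\in R_0$ and of matrices $g_i\in{\rm GL}_2^+(\IR)$ for $i\in R_k-b_k$, $1\le k\le s$. Let $\mathcal Z$ be the definable set of $(y,z)$ with $z\in\mathcal F^n$ and
\begin{equation}\label{eq:Z}
j(z)\in X(\IC),\qquad z_i=\tau_i\quad(i\in R_0),\qquad z_i=g_iz_{b_k}\quad(i\in R_k-b_k).
\end{equation}
Each conjugate of $p$ over $F$ is optimal for $X$, with the same partition and the same $\Delta$. It gives a point of $\mathcal Z$ at which the coordinates of $y$ have degree at most $2$ and multiplicative height polynomial in $\Delta$. For the $\tau_i$ this follows from the reduction theory of binary quadratic forms, and for the $g_i$ from Lemma 5.2 \cite{HP12}.

Suppose that $\Delta$ is large. By \eqref{eq:lgo} we can apply (B) with a small $\epsilon$. We get a path $(y,z)$ in $\mathcal Z$, and after conjugating $p$ we may assume $j(z(0))=p$.

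Regard the $\tau_i$ and the entries of the $g_i$ as complex coordinates. As $y$ is semi-algebraic, its image lies in a complex algebraic set $Y$ of dimension at most $1$. Remove from $Y$ the points where some $\det g_i$ vanishes. The equations \eqref{eq:Z} define a complex analytic subset of $Y\times\IH^n$ that contains the path. Let $t_0<1$ be maximal such that $z$ is constant on $[0,t_0]$. Then $z$ is not constant on any neighborhood of $(y(t_0),z(t_0))$ in the analytic set. So there is a holomorphic map from a disc to this set, passing through $(y(t_0),z(t_0))$, along which $z$ is not constant. From now on $y$ and $z$ denote functions on this disc.

Let $W\subset X$ be the complex Zariski closure of the image of $j(z)$. It is irreducible of positive dimension and contains $p$. Let $l\ge1$ be the number of equivalence classes of non-constant functions $j(z_i)$ under modular equations. Let $e$ be the number of $k\ge1$ such that $z_i$ is constant for some $i\in R_k$. The constant coordinates of $W$ are coordinates of $p$, so $\dim\spc W\le l+e$.

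Over $\IC(y)$, any one $z_i$ in a class determines the others, and $z_i\in\IC(y)$ for $i\in R_0$. So $\IC(z)$ has transcendence degree at most $1+s-e$. By (C) we get
\[
\dim W\ge l+1-(1+s-e)\ge\dim\spc W-s.
\]
Thus $\delta(W)\le s=\delta(p)$. This contradicts the optimality of $p$.
\end{proof}

\begin{lemma}\label{lem:varieties}
Let $X\subset Y(1)^n$ be irreducible and let $c>0$. There are only finitely many optimal subvarieties $A$ of $X$ all of whose constant coordinates have height at most $c\,\ell(\spc A)$.
\end{lemma}
\begin{proof}
We use induction on $\dim X$, the case of a point being trivial. By (D) we may fix $B$ and $T$. If $B$ is empty, then $A$ is one of the finitely many components of $X\cap T$. Otherwise we may fix a component $X_1$ of $X\cap(Y(1)^B\times T)$ that contains $A$. Let $X_2$ be the closure of $\pi_B(X_1)$, and choose a closed $Z\subsetneq X_1$ outside of which $X_1\to X_2$ is flat.

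If $A\subset Z$, then $A$ is optimal for a component of $Z$, and the induction hypothesis applies. Suppose $A\not\subset Z$. As $A$ is a component of $X\cap(\spc a\times T)$, it is a component of the fiber of $X_1$ above $a$. Hence $\dim A=\dim X_1-\dim X_2$.

We claim that $a$ is optimal for $X_2$. Suppose that $a\in W\subset X_2$, with $W$ irreducible of positive dimension and $\delta(W)\le\delta(a)$. Let $W'$ be a component of the preimage of $W$ in $X_1$ that contains $A$. By flatness $\dim W'=\dim W+\dim A$. Since $W'\subset\spc W\times T$, we find
\[
\delta(W')\le\delta(W)+\dim T-\dim A\le\delta(a)+\dim T-\dim A=\delta(A).
\]
This contradicts the optimality of $A$ and proves the claim.

Finally, $h(a)\le c\,\ell(\spc A)\le c(1+\log N(T))\,\ell(\spc a)$. Lemma \ref{lem:points} leaves finitely many $a$, and each gives finitely many $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
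Let $A$ be optimal and meet $U$, and put $S=\spc A$. Choose a set $B$ of $\dim A$ coordinates that are algebraically independent on $A$. Consider the points of $A\cap U$ that lie on no other component of $X\cap S$ and are isolated in their fiber of $\pi_B|_A$. They form a dense open subset of $A$. Since $\pi_B|_A$ is dominant, this subset contains an algebraic point $p$ such that $p_i$ is a root of unity for all $i\in B$.

Let $S'\subset S$ be obtained by replacing $S_k$ with the point $\pi_{R_k}(p)$ for each class $R_k$ that meets $B$. Then $S'$ is weakly special and $p$ is isolated in $X\cap S'$. Roots of unity have height zero, so $\ell(S')=O(\ell(S))$ by Lemma \ref{lem:isog}. The hypothesis gives $h(p)=O(\ell(S))$ with a constant independent of $A$. This bounds the constant coordinates of $A$, and Lemma \ref{lem:varieties} applies.
\end{proof}

\subsection{Conclusion}

Theorems \ref{thm:main}(ii) and \ref{thm:twist}(ii) follow from Proposition \ref{prop:finite} and the corresponding parts (i).

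Every irreducible $A\subset X$ lies in an optimal $A'$ with $\delta(A')\le\delta(A)$. Indeed, we can take $A'$ maximal among the irreducible subvarieties of $X$ that contain $A$ and satisfy this inequality.

\begin{proof}[Proof of Corollary \ref{cor:pink}]
An atypical subvariety has defect less than $n-\dim X=\delta(X)$. So it lies in an optimal subvariety different from $X$. By Theorem \ref{thm:main}(ii) the latter is contained in $X\smallsetminus U$ or belongs to a finite set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}(ii)]
If $X\cap S$ has an isolated point, then $S$ has codimension at least $r$. So by part (i) and Proposition \ref{prop:finite} with $U=X$, there are only finitely many optimal subvarieties. Part (i) also shows that $X\cap S$ is finite for every weakly special $S$ of codimension at least $r$, because the height is unbounded on any curve.

Let $p\in X$ lie in a special subvariety of codimension at least $r+1$. Then $p$ is algebraic and lies in an optimal $A$ with $\delta(A)\le n-r-1$. Suppose $\dim A\ge1$. Replace $\dim A-1$ of the curve factors of $\spc A$ by the corresponding projections of $p$. We get a weakly special $S$ of dimension $\delta(A)+1\le n-r$. Near $p$ it is cut out of $\spc A$ by $\dim A-1$ equations. Hence $A\cap S$ is infinite, a contradiction. So $A=\{p\}$, and $p$ belongs to a finite set.
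\end{proof}

\end{document}
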